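\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\Lin}{\mathcal L}
\newcommand{\Ce}{\mathrm C}
\newcommand{\y}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[What do automatic ergodic rates imply?]{What do automatic ergodic rates imply? Every separable space without $c_0$ embeds into a space with few operators}
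\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every separable Banach space not containing $c_0$ embeds isometrically into a separable space on which each operator is a scalar plus a weakly compact, completely continuous operator. This space is indecomposable, and it can be chosen so that every mean ergodic theorem on it holds with the rate $1/t$. Neither property is possible for a separable space containing $c_0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $-A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a complex Banach space $X$, and consider the Ces\`aro means
\[
\Ce_t(A):=\frac1t\int_0^tT(s)\,ds,\qquad t>0.
\]
The semigroup is \emph{mean ergodic} if they converge strongly. The limit is then the projection $Q$ onto $\ker(A)$ along $\overline{\ran}(A)$.

Gomilko, Haase and Tomilov \cite{GHT} and Gomilko and Tomilov \cite{GT} related the speed of convergence at an individual vector to the domains of functions of $A$. The fastest nontrivial speed is $1/t$, and a multiplication semigroup on $L_1$ already exhibits a whole scale of slower ones. A speed common to all vectors is much rarer. By the uniform boundedness principle and Lin's theorem \cite{Lin}, it exists only if $\ran(A)$ is closed, and then
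\begin{equation}\label{rate}
\|\Ce_t(A)-Q\|=\mathrm O(1/t),\qquad t\to\infty .
\end{equation}

The inverse theorems of \cite{GT} lead from a rate to a property of a vector. Here we pass from rates to a property of the space. Say that $X$ has \emph{automatic rates} if \eqref{rate} holds for every mean ergodic bounded $C_0$-semigroup on $X$, and its discrete analogue holds for every mean ergodic power-bounded operator.

\emph{Inverse Problem:} Which Banach spaces occur as subspaces of separable spaces with automatic rates?

A space with a basis has automatic rates only if it is finite-dimensional, by results of Fonf, Lin and Wojtaszczyk \cite{FLW} and Mugnolo \cite{Mu}. On the other hand, Lotz \cite{Lo} showed that on certain nonseparable spaces, such as $L_\infty$, strong ergodicity implies uniform ergodicity and every $C_0$-semigroup has a bounded generator. The latter is now called the \emph{Lotz property}. In the separable setting one is led to spaces with few operators. A subspace of the Gowers--Maurey space \cite{GM} with no Schauder decomposition was found in \cite{AKP}. The recent preprint \cite{AABB} treats the Lotz property by means of a subspace of the Argyros--Motakis space.

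To prescribe a subspace one has to face a problem from Banach space geometry. A space is \emph{indecomposable} if it is not the direct sum of two closed infinite-dimensional subspaces. By Sobczyk's theorem \cite{So}, $c_0$ is complemented in every separable superspace, so a separable indecomposable space cannot contain it.

\emph{Embedding Problem:} Does every separable space not containing $c_0$ embed into a separable indecomposable space?

Argyros and Raikoftsalis \cite{AR} proved this for reflexive spaces. Building on the work of Argyros and Haydon \cite{AH}, the authors of \cite{Aetal} embedded every separable uniformly convex space into a space on which all operators are scalar plus compact. To our knowledge the general case has remained open. We solve both problems.

\begin{theorem}\label{main}
For a separable Banach space $E$ the following are equivalent.
\begin{itemize}
\item[(i)] $E$ contains no isomorphic copy of $c_0$.
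\item[(ii)] $E$ embeds into a separable space on which every bounded operator has the form $\lambda I+S$ with $S$ weakly compact and completely continuous.
\item[(iii)] $E$ embeds into a separable indecomposable space.
\item[(iv)] $E$ embeds into a separable space with automatic rates.
\item[(v)] $E$ embeds into a separable space with the Lotz property.
\end{itemize}
If (i) holds, then a single space containing $E$ isometrically serves in (ii)--(v).
\end{theorem}

The operators $S$ in (ii) are strictly singular, and the product of any two of them is compact. We show that they cannot in general be made compact.

We outline the proof. We adjoin to $E$ new vectors indexed by a forest. Along each branch they satisfy upper estimates so close to those of the basis of $c_0$ that a sequence in $E$ with the same estimates must tend to zero. Different branches receive incomparable estimates. As a result, every operator maps each branch asymptotically into its own span. In addition, if a finite family of vectors is small on average against every functional, then each of its members is imitated by a random vertex of the forest. This transfers the rigidity of the branches to the whole space. The main point is that all these relations can be imposed without collapsing the norm, and we prove this by a nonlinear rule for extending functionals.

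Several ingredients have a history. Enlarging a given space by successive finite-dimensional steps goes back to Bourgain and Pisier \cite{BP}. The extension rule is modelled on the disjointification behind Pe{\l}czy\'nski's theorem on operators on $C(K)$ \cite{Pe}. Testing an operator on a vector against a functional which annihilates that vector is familiar from \cite{GM}, \cite{Ko} and \cite{AH}. Coding by weights is due to Maurey and Rosenthal \cite{MR}, and the ordinal index argument to Bourgain \cite{Bo}. For the ergodic statements we combine few operators with a failure of the compact approximation property; compare \cite{AKP} and \cite{AABB}.

Sections \ref{construction} and \ref{operators} contain the construction and its analysis. Theorem \ref{main} is deduced in Section \ref{rates}, and Section \ref{optimality} discusses its sharpness. The Appendix provides the version of the trace argument of Enflo \cite{En} and Szankowski \cite{Sz} that we need.

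\subsection{Notation and conventions}
We write $B_X$ for the closed unit ball of $X$ and $\Lin(X)$ for the algebra of bounded operators on $X$. An operator is \emph{completely continuous} if it maps weakly null sequences to norm null ones. The operators which are both weakly compact and completely continuous form an ideal $\J(X)$ of $\Lin(X)$, and the product of two of its members is compact. We put $\N=\{1,2,\dots\}$. Finite families of vectors are nonempty and may contain repetitions.

\section{Preliminaries}

\subsection{Diffuse sets}
For a finite family $\y=(y_l)_{l\le N}$ in a Banach space $X$ put
\[
\pi(\y):=\sup_{f\in B_{X^*}}\frac1N\sum_{l=1}^N|f(y_l)| .
\]
Call $\Sigma\subset B_X$ \emph{diffuse} if it contains families with arbitrarily small $\pi(\y)$.

Passing to a subfamily of proportion at least $1/n$ multiplies $\pi$ by at most $n$. Hence a finite union of non-diffuse sets is not diffuse. The set $\{y\in B_X:|f(y)|\ge c\}$ is not diffuse for $f\in X^*$ and $c>0$. Therefore \emph{the intersection of a diffuse set with a weak neighbourhood of zero is diffuse}.

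\begin{lemma}\label{scalar}
Let $T\in\Lin(X)$. Suppose that for every $\delta>0$ the set
$\{y\in B_X:\dist(Ty,\C y)>\delta\}$
is not diffuse. Then $T-\lambda I\in\J(X)$ for some $\lambda\in\C$.
\end{lemma}

\begin{proof}
Every diffuse set belongs to an ultrafilter on $B_X$ consisting of diffuse sets, and any such ultrafilter converges weakly to zero. Let $\mathfrak U$ be the set of these ultrafilters $\mathcal U$ for which $\lim_{\mathcal U}\|y\|>0$. By the hypothesis, for each $\mathcal U\in\mathfrak U$ there is a scalar $\lambda_{\mathcal U}$ with $\lim_{\mathcal U}\|Ty-\lambda_{\mathcal U}y\|=0$.

Given $\mathcal U,\mathcal V\in\mathfrak U$, define an ultrafilter $\mathcal W$ by
\[
\Sigma\in\mathcal W\iff\{y:\{z:(y+z)/2\in\Sigma\}\in\mathcal V\}\in\mathcal U .
\]
If $\Sigma\in\mathcal W$, we can choose first $\y$ and then $\mathbf z$, with $\pi(\y)$ and $\pi(\mathbf z)$ as small as we wish, so that all $(y_l+z_{l'})/2$ lie in $\Sigma$. Thus $\Sigma$ is diffuse. Weak lower semicontinuity of the norm gives $\lim_{z,\mathcal V}\|ay+a'z\|\ge\|ay\|$ for all scalars $a,a'$. So $\mathcal W\in\mathfrak U$, and from
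\[
\lim_{y,\mathcal U}\lim_{z,\mathcal V}
\|(\lambda_{\mathcal U}-\lambda_{\mathcal W})y+(\lambda_{\mathcal V}-\lambda_{\mathcal W})z\|=0
\]
we get $\lambda_{\mathcal U}=\lambda_{\mathcal W}$ and then $\lambda_{\mathcal V}=\lambda_{\mathcal W}$. Let $\lambda$ be the common value (zero if $\mathfrak U$ is empty), and let $S=T-\lambda I$.

Fix $\delta>0$. The set $\Sigma=\{y\in B_X:\|Sy\|>\delta\}$ is not diffuse. Hence there is $\eta>0$ such that all convex combinations of the functions $f\mapsto|f(y)|$, $y\in\Sigma$, have maximum at least $\eta$ on the weak$^*$ compact set $B_{X^*}$. Separate them from the real continuous functions with maximum less than $\eta$. This gives a probability measure $\mu$ on $B_{X^*}$ with $\int|f(y)|\,d\mu(f)\ge\eta$ for $y\in\Sigma$. Consequently
\[
\|Sy\|\le\delta\|y\|+C_\delta\int|f(y)|\,d\mu(f),\qquad y\in X .
\]
In the terminology of \cite[Chapter 15]{DJT}, $S$ is absolutely continuous. It is completely continuous by dominated convergence. If $j:X\to L_2(\mu)$ is the evaluation map, the Hahn--Banach theorem yields
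$S^*B_{X^*}\subset\delta B_{X^*}+C_\delta j^*B_{L_2(\mu)^*}$.
The last set is weakly compact and $\delta$ is arbitrary. So $S^*$ is weakly compact by Grothendieck's criterion, and so is $S$.
\end{proof}

\subsection{Families of finite sets}
A family of finite subsets of $\N$ is \emph{regular} if it contains the singletons, is compact in $\{0,1\}^{\N}$, is closed under taking subsets, and is spreading. The last condition means that along with $\{n_1<\dots<n_r\}$ it contains each $\{n_1'<\dots<n_r'\}$ with $n_i'\ge n_i$. Finite unions of regular families are regular.

We view families as trees under end-extension. For every countable ordinal $\alpha$ there is a regular family whose restriction to each infinite set has rank at least $\alpha$. The Schreier family $\mathcal S_\alpha$ of \cite{AA} is an example.

\begin{lemma}\label{families}
Let $E$ be a separable Banach space not containing $c_0$. There are regular families $\M_0\subset\M_1\subset\cdots$ with the following properties.
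\begin{itemize}
\item[(a)] Every infinite set contains arbitrarily large members of $\M_0$.
\item[(b)] Let $L\subset\N$ be infinite and $(e_s)_{s\in L}\subset E$. If the sums $\sum_{s\in B}\pm e_s$ with $B\in\M_0$, $B\subset L$, are uniformly bounded, then $e_s\to0$.
\item[(c)] Let $W_1<W_2<\cdots$ be finite intervals, $s_n\in W_n$, $j\ge1$ and $\eta>0$. There are a finite set $\Lambda$ with $\{s_n:n\in\Lambda\}\in\M_j$ and a probability measure $c$ on $\Lambda$ such that
\[
c(\{n:W_n\cap B\ne\emptyset\})\le\eta,\qquad B\in\M_{j-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $D\subset E$ be countable and dense. For $r\in\N$ let $\mathcal T_r$ be the tree of finite sequences $(v_i)$ in $D$ with $\|v_i\|\ge1/r$ and $\|\sum\pm v_i\|\le r$ for all signs. By the Bessaga--Pe{\l}czy\'nski theorem \cite{BeP}, an infinite branch would produce a copy of $c_0$. So $\mathcal T_r$ is well-founded, and it has countable rank since it is countable. Choose $\M_0$ so that its rank on each infinite set is infinite and exceeds all these ranks. Then (a) holds.

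If (b) failed, we could assume, after passing to a subsequence and making a summable perturbation, that the $e_s$ lie in $D$ and are bounded away from zero. Then $B\mapsto(e_s)_{s\in B}$ would be a strictly increasing map from the restriction of $\M_0$ to an infinite set into some $\mathcal T_r$. This contradicts the choice of rank.

Suppose $\M_{j-1}$ is chosen. For rational $\eta>0$, let $\mathcal G_\eta$ consist of the finite sets which carry no probability measure $c$ with $c(B)\le\eta$ for all $B\in\M_{j-1}$. The functions $B\mapsto1_B(n)$ tend to zero pointwise, hence weakly in $C(\M_{j-1})$. By Mazur's theorem the tree $\mathcal G_\eta$ has no infinite branch; this is Pt\'ak's lemma. Choose $\M_j\supset\M_{j-1}$ so that its rank on each infinite set exceeds the ranks of all $\mathcal G_\eta$.

In (c) we may take $\eta$ rational. Comparing ranks, we find $\Lambda$ with $\{s_n:n\in\Lambda\}\in\M_j$ and $\{\max W_n:n\in\Lambda\}\notin\mathcal G_\eta$. This gives the required measure, because $\{\max W_n:W_n\cap B\neq\emptyset\}\in\M_{j-1}$ whenever $B\in\M_{j-1}$.
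\end{proof}

\section{Construction of the space}\label{construction}

In this section and the next we assume that
\begin{center}
\emph{$E$ is separable and does not contain $c_0$, and $P:E\to c_0$ is a linear contraction.}
\end{center}
We fix the families $\M_j$ of Lemma \ref{families} and prove the following result. The operator $P$ is needed only for (iv) and (v) of Theorem \ref{main}. For (ii) and (iii) one may take $P=0$.

\begin{theorem}\label{few}
There is an infinite-dimensional separable Banach space $X$ containing $E$ isometrically such that $\Lin(X)=\C I+\J(X)$ and $P$ extends to a contraction from $X$ into $\overline{P(E)}$.
\end{theorem}

\subsection{A lattice norm}
Suppose $\N$ carries a partial order $\preceq$ such that $s\preceq t$ implies $s\le t$ and the predecessors of each element form a chain. We call its elements \emph{vertices} and put $\cone(t)=\{s:s\succeq t\}$. For finitely supported $\phi:\N\to\C$ write
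\[
|\phi|(B):=\sum_{s\in B}|\phi(s)|,\qquad
\ch(\phi):=\sup\{|\phi|(B):B\text{ is a chain}\}.
\]
Let $\Phi_0=\{\phi:\ch(\phi)\le3\}$. For $j\ge1$ let $\Phi_j$ consist of those $\phi$ for which
\begin{equation}\label{Phi}
\phi=0\text{ on }\cone(j),\qquad \ch(\phi)\le j!,\qquad
|\phi|(B)\le2^{-j}\ \text{ for all chains }B\in\M_{j-1}.
\end{equation}
These sets are convex and solid, that is, stable under decreasing the modulus. Let $\|\cdot\|_\Phi$ be the Minkowski functional of $\bigcup_n(\Phi_0+\dots+\Phi_n)$. It is a lattice norm, and
\begin{equation}\label{lattice}
\tfrac14\|\phi\|_\infty\le\|\phi\|_\Phi\le\tfrac13\ch(\phi).
\end{equation}
If $\phi$ is supported in $\{1,\dots,n\}$, then $\|\phi\|_\Phi$ depends only on the order on this set. We may therefore use the norm while the order is being constructed.

\subsection{The recursion}
Let $X_{00}=E\oplus c_{00}$ algebraically, and denote the unit vectors of $c_{00}$ by $h_s$. Let $\mathcal D\subset X_{00}$ be the sum of a countable dense subset of $E$ and the $(\mathbb Q+i\mathbb Q)$-span of the $h_s$. List all pairs $(p,\y)$, where $p\ge0$ is an integer and $\y$ is a finite family in $\mathcal D$, so that each pair occurs infinitely often.

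We construct consecutive finite intervals $\Gamma_1<\Gamma_2<\cdots$ partitioning $\N$, called \emph{stages}, together with the order $\preceq$. Put
\[
\Gamma_{\le k}=\Gamma_1\cup\dots\cup\Gamma_k,\qquad X_0=E,\qquad
X_k=E\oplus\spn\{h_s:s\in\Gamma_{\le k}\}.
\]
For a linear functional $f$ on $X_k$, let $\hat f(s)=f(h_s)$ for $s\in\Gamma_{\le k}$ and $\hat f(s)=0$ otherwise.

At step $k$ we also define $\eps_k>0$, an integer $d_k\ge0$, a nonnegative sequence $a_k\in c_0$, an extension $P:X_k\to P(E)$, and a seminorm $\beta_k$ on functionals. We then set
\begin{equation}\label{dual}
\|f\|_{(k)}:=\max\bigl\{\|f|_E\|,\ \|\hat f\|_\Phi,\ \beta_1(f),\dots,\beta_k(f)\bigr\},
\end{equation}
with $\|f\|_{(0)}=\|f\|_{E^*}$.

Let $(p,\y)$, $\y=(y_l)_{l\le N}$, be the $k$-th pair of the list. It is \emph{admissible at step $k$} if $1\le p<k$, all $y_l$ lie in $X_{k-1}$,
\begin{equation}\label{adm1}
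\max_l|f(y_l)|\le1\quad\text{and}\quad
\frac1N\sum_l|f(y_l)|\le\frac{2^{-d_p}\eps_p^2}{160}
\qquad\text{whenever }\|f\|_{(k-1)}\le1,
\end{equation}
and
\begin{equation}\label{adm2}
\bigl\|a_p+\max_l|Py_l|\bigr\|_\infty<3,
\end{equation}
where the maximum is taken coordinatewise.

\emph{If the pair is admissible}, we call $p$ the \emph{parent} of $k$. We let $\Gamma_k$ have $N|\Gamma_p|$ elements and identify it with $\Gamma_p\times\{1,\dots,N\}$. The vertex $s=(\omega,l)$ is declared an immediate successor of $\omega$, and we write $y(s)=y_l$. We put
\[
\eps_k=\eps_p,\qquad d_k=d_p+1,\qquad a_k=a_p+\max_l|Py_l|,\qquad Ph_s=Py(s),
\]
and
\begin{equation}\label{beta}
\beta_k(f):=\frac1{\eps_k}\max_{l\le N}\frac1{|\Gamma_p|}\sum_{\omega\in\Gamma_p}
\bigl|f(h_{(\omega,l)}-y_l)\bigr| .
\end{equation}

\emph{Otherwise} we call $k$ a \emph{root stage}. We let $\Gamma_k$ consist of $8k$ minimal vertices, and put $\eps_k=1/k$, $d_k=0$, $a_k=0$, $\beta_k=0$, and $Ph_s=0$ for $s\in\Gamma_k$. There are infinitely many root stages, since pairs with $p=0$ are never admissible.

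Let $K$ be the set of linear functionals on $X_{00}$ with $\|f|_{X_k}\|_{(k)}\le1$ for all $k$, and put $\|x\|=\sup_{f\in K}|f(x)|$. This is finite by \eqref{lattice}. We will see in Corollary \ref{standard} that it is a norm, and we let $X$ be the completion. The set $K$ is absolutely convex and pointwise closed, so $B_{X^*}=K$ by the bipolar theorem. The countable set $\mathcal D$ is dense in $X$.

Let $f$ be a coordinate functional of $c_0$ composed with $P$. Then $\beta_k(f)=0$ for all $k$, and by \eqref{adm2} the sum of $|f(h_s)|$ over any finite chain is at most $3$. Thus $f\in K$. This shows that $P$ extends to a contraction $X\to\overline{P(E)}$.

\subsection{Extension of functionals}
An antichain $\Delta$ of vertices is called \emph{thin} if
\[
|\Delta\cap\Gamma_k|\le\tfrac1{16}\,2^{-d_k}\eps_k|\Gamma_k|\qquad\text{for all }k .
\]
Let $\|\phi\|_\Phi\le1$. We say that a functional $g$ on $X_k$ is \emph{controlled by $\phi$} if
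\begin{itemize}
\item $\|g|_E\|\le4$ and $\beta_i(g)\le4$ for $i\le k$;
\item on $\Gamma_{\le k}$, the function $\hat g-\phi$ is bounded by $8$ and supported on a thin antichain.
\end{itemize}
In this case $\|\hat g\|_\Phi\le1+8/3$ by \eqref{lattice}, so that $\|g\|_{(k)}\le4$.

The next lemma is the basic tool of the paper. Its constants do not depend on the number of stages crossed.

\begin{lemma}\label{extension}
Let $0\le n<q$, and let $t$ be a minimal vertex. Suppose that $\|\phi\|_\Phi\le1$, $\|f\|_{(q)}\le1$, and $|\phi|\le|\hat f|$ on $W=\Gamma_{n+1}\cup\dots\cup\Gamma_q$. Then every functional $g$ on $X_n$ controlled by $\phi$ has an extension to $X_q$ which is controlled by $\phi$ and satisfies:
\begin{itemize}
\item[(a)] $\beta_k(g)\le3$ for $n<k\le q$;
\item[(b)] $\hat g=\phi$ on $W\cap\cone(t)$;
\item[(c)] $\hat g(s)=\phi(s)$ if $s\in\Gamma_k\subset W$ is not minimal and $|g(y(s))|,|f(y(s))|\le\eps_k$.
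\end{itemize}
\end{lemma}

\begin{proof}
It suffices to pass from $X_{k-1}$ to $X_k$. At a root stage put $\hat g=\phi$ on $\Gamma_k$. Otherwise let $(p,\y)$ be the pair used at step $k$, and write $\eps=\eps_k$.

Call an index $l$ \emph{heavy} if $\max\{|g(y_l)|,|f(y_l)|\}>\eps$. We have $\|g\|_{(k-1)}\le4$ and $\|f\|_{(k-1)}\le1$. So \eqref{adm1} shows that $|g(y_l)|\le4$ for all $l$, and that the proportion of heavy indices is at most
\begin{equation}\label{heavy}
\frac5\eps\cdot\frac{2^{-d_p}\eps^2}{160}=\frac{2^{-d_k}\eps}{16}.
\end{equation}

Let $\Delta$ be the support of $\hat g-\phi$ in $\Gamma_{\le k-1}$. Call $\omega\in\Gamma_p$ \emph{blocked} if $\omega\succeq s$ for some $s\in\Delta\cup\{t\}$. Only $p$ and its ancestor stages can contain such an $s$, and all of them have the parameter $\eps$. Within each of these stages, all vertices lie below the same number of elements of $\Gamma_p$. The root stage among them has $8/\eps$ vertices. Hence the proportion of blocked $\omega$ is at most
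\begin{equation}\label{blocked}
\frac\eps8+\sum_{d\ge0}\frac{2^{-d}\eps}{16}=\frac\eps4 .
\end{equation}

Now define
\[
g(h_{(\omega,l)}):=
\begin{cases}
g(y_l),&\text{if $l$ is heavy and $\omega$ is not blocked},\\
\phi(\omega,l),&\text{otherwise}.
\end{cases}
\]
The vertices added to $\Delta$ are mutually incomparable and have no predecessors in $\Delta$. The enlarged set is therefore an antichain, and it is thin by \eqref{heavy}. On it $|\hat g-\phi|\le4+4$. Properties (b) and (c) are clear.

It remains to check (a). If $l$ is heavy, then by \eqref{blocked} the average over $\omega$ in \eqref{beta} is at most $8\cdot\eps/4$. If $l$ is not heavy, this average is at most
\[
|g(y_l)|+\frac1{|\Gamma_p|}\sum_\omega|f(h_{(\omega,l)})|
\le|g(y_l)|+|f(y_l)|+\eps\beta_k(f)\le3\eps .
\]
Thus $\beta_k(g)\le3$.
\end{proof}

If $\phi$ vanishes outside $\Gamma_{\le n}$, we may take $f=0$ and continue through all stages. This extends $g$ to an element of $4K$.

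\begin{corollary}\label{standard}
\begin{itemize}
\item[(a)] Every functional $g$ on $X_n$ with $\|g\|_{(n)}\le1$ has an extension in $4K$ such that $g(h_s)=0$ whenever $s\in\Gamma_k$, $k>n$, is not minimal and $|g(y(s))|\le\eps_k$.
\item[(b)] For every minimal vertex $t$, each $e^*\in B_{E^*}$ has an extension in $K$ vanishing on all $h_s$ with $s\succeq t$.
\end{itemize}
In particular, $\|\cdot\|$ is a norm on $X_{00}$, and it agrees with the original norm on $E$.
\end{corollary}

\begin{proof}
In (a), $g$ is controlled by $\hat g$. In (b), $4e^*$ is controlled by $0$. Apply the preceding observation.
\end{proof}

The same lemma lets us join functionals that live on successive groups of stages. This provides lower estimates for the norm of $X$.

\begin{lemma}\label{gluing}
Let $q_0<q_1<\dots<q_r$. For $1\le i\le r$ let $x_i\in X_{q_i}$, and let $g_i$ be a functional on $X_{q_i}$ which vanishes on $X_{q_{i-1}}$ and has $\|g_i\|_{(q_i)}\le1$. If $\|\sum_i\hat g_i\|_\Phi\le1$, then there is $F\in X^*$ with
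\[
\|F\|\le4,\qquad |F(x_i)|\ge|g_i(x_i)|,\quad 1\le i\le r.
\]
\end{lemma}

\begin{proof}
The $\hat g_i$ have disjoint supports, so all their signed partial sums have $\Phi$-norm at most one. Start with $F=0$ on $X_{q_0}$. Suppose $F$ is defined on $X_{q_{i-1}}$ and is controlled by $\phi=\sum_{j<i}\theta_j\hat g_j$, where $\theta_j=\pm1$.

Extend $F$ to $X_{q_i}$ by Lemma \ref{extension} with $f=0$. Choose $\theta_i=\pm1$ so that $|F(x_i)+\theta_ig_i(x_i)|\ge|g_i(x_i)|$, and replace $F$ by $F+\theta_ig_i$. Nothing changes on $X_{q_{i-1}}$, and the new seminorms $\beta_k$ are at most $3+1$. So the new functional is controlled by $\phi+\theta_i\hat g_i$. After $r$ steps, extend $F$ to an element of $4K$.
\end{proof}

\section{Operators on the space}\label{operators}

A \emph{branch} is an infinite chain $b=\{t_0\prec t_1\prec\cdots\}$ containing all predecessors of its elements. Put $H_b=\spn\{h_s:s\in b\}$.

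Let $t$ be a vertex and let $B\in\M_t$ be a chain contained in $\cone(t)$. If $\phi\in\Phi_j$, then $|\phi|(B)$ is at most $3$ for $j=0$, at most $j!$ for $1\le j<t$, zero for $j=t$, and at most $2^{-j}$ for $j>t$. Therefore
\begin{equation}\label{upper}
\sum_{s\in B}|f(h_s)|\le m_t\|f\|,\qquad f\in X^*,\qquad\text{where } m_t:=4+2\,(t-1)!\,.
\end{equation}
Together with Lemma \ref{families}(a), this shows that $(h_s)_{s\in b}$ is weakly null for every branch $b$. The next result exploits the gap between $m_t$ and the number $t!$ in \eqref{Phi}.

\begin{proposition}\label{branch}
For every $T\in\Lin(X)$ and every branch $b$,
\[
\dist(Th_s,E+H_b)\to0,\qquad s\to\infty,\ s\in b .
\]
\end{proposition}

\begin{proof}
Suppose not. The images of the $Th_s$ in $X/\overline{E+H_b}$ are weakly null but not norm null, so they do not form a totally bounded set. Each $X_k$ has a finite-dimensional image in this quotient. Hence there is $\delta>0$ such that, for every $k$, we have $\dist(Th_s,X_k+H_b)>2\delta$ for infinitely many $s\in b$.

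Using the Hahn--Banach theorem, choose inductively integers $k_0<k_1<\cdots$, vertices $s_n\in b$, vectors $x_n\in X_{k_n}$, and functionals $f_n$ on $X_{k_n}$ such that
\begin{gather*}
s_n\in W_n:=\Gamma_{k_{n-1}+1}\cup\dots\cup\Gamma_{k_n},\qquad
\|x_n-Th_{s_n}\|\le2^{-n},\\
\|f_n\|_{(k_n)}<1,\qquad |f_n(x_n)|>2\delta,\qquad
f_n=0\text{ on }X_{k_{n-1}},\qquad \hat f_n=0\text{ on }b .
\end{gather*}
Write $\hat f_n$ as a finite sum $\sum_j\phi_{n,j}$ with $\phi_{n,j}\in\Phi_j$. On replacing $\phi_{n,j}$ by $\hat f_n|\phi_{n,j}|/\sum_i|\phi_{n,i}|$, we may assume that $\sum_j|\phi_{n,j}|=|\hat f_n|$. In particular, all $\phi_{n,j}$ are supported in $W_n\setminus b$.

\emph{Step 1: improving the functionals.} We claim that there are $C\ge8$, a vertex $t_*\in b$, and, for $n$ in an infinite set, functionals $g_n$ on $X_{k_n}$ vanishing on $X_{k_{n-1}}$ such that
\[
\|g_n\|_{(k_n)}\le5,\qquad |g_n(x_n)|\ge\delta,\qquad \hat g_n=\xi_n+\zeta_n .
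\]
Here $\xi_n$ and $\zeta_n$ are supported in $W_n$, and
\begin{equation}\label{split}
\ch(\xi_n)\le C,\qquad \xi_n=0\text{ on }\cone(t_*),\qquad
\Bigl\|\sum_{n\in\Lambda}\zeta_n\Bigr\|_\Phi\le2\ \text{ for all finite }\Lambda .
\end{equation}

For $L\in\N$ set
\[
\rho_{n,L}:=1_{\N\setminus\cone(t_L)}\sum_{j\le L}\phi_{n,j}.
\]
Then $|\rho_{n,L}|\le|\hat f_n|$ and $\ch(\rho_{n,L})\le3+\sum_{j=1}^Lj!$. Apply Lemma \ref{extension} to the zero functional on $X_{k_{n-1}}$, with $\phi=\rho_{n,L}$, $f=f_n$ and $t=t_0$. We obtain $g_{n,L}$ on $X_{k_n}$ with
\[
\|g_{n,L}\|_{(k_n)}\le4,\qquad \hat g_{n,L}=\rho_{n,L}+\psi_{n,L},
\]
where $\psi_{n,L}$ is supported in $W_n\setminus\cone(t_0)$ and $\ch(\psi_{n,L})\le8$.

Suppose first that for some $L$ we have $|g_{n,L}(x_n)|\ge\delta$ for infinitely many $n$. Then the claim holds with $g_n=g_{n,L}$, $\xi_n=\hat g_n$, $\zeta_n=0$ and $t_*=t_L$.

Otherwise we select infinitely many indices $n$, and integers $L_n$, with $|g_{n,L_n}(x_n)|<\delta$. At each selection we choose $L_n$ before $n$. We take it so large that, for every previously selected $n'$, we have $t_{L_n}>\max W_{n'}$ and $\phi_{n',j}=0$ for $j>L_n$. Put $g_n=f_n-g_{n,L_n}$, $\xi_n=-\psi_{n,L_n}$, $t_*=t_0$, and
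\[
\zeta_n=\sum_{j>L_n}\phi_{n,j}+1_{\cone(t_{L_n})}\sum_{j\le L_n}\phi_{n,j}
=:\zeta_n'+\zeta_n''.
\]
Only the last condition in \eqref{split} needs checking. Different $\zeta_n'$ involve disjoint sets of indices $j$, so any finite sum of them has $\Phi$-norm at most one.

Next let $n'<n$, and suppose that $s'\in W_{n'}\setminus b$ is comparable with some $s\succeq t_{L_n}$. Since $s'<t_{L_n}\le s$, both $s'$ and $t_{L_n}$ lie below $s$. Thus $s'\prec t_{L_n}$ and $s'\in b$, which is false. Hence each chain meets the support of at most one $\zeta_n''$. The conditions defining $\Phi_j$ concern only single vertices and chains. So, for each $j$, any finite sum over $n$ of the functions $1_{\cone(t_{L_n})}\phi_{n,j}$ lies in $\Phi_j$. It follows that any finite sum of the $\zeta_n''$ also has $\Phi$-norm at most one. The claim is proved.

\emph{Step 2: comparing the upper and lower estimates.} Fix $t\in b$ with $t\succeq t_*$, and discard the finitely many $n$ with $s_n\notin\cone(t)$. By Lemma \ref{families}(c) there are a finite set $\Lambda$ of the remaining indices and numbers $c_n\ge0$, $n\in\Lambda$, such that $\{s_n:n\in\Lambda\}\in\M_t$ and
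\[
\sum_{n\in\Lambda}c_n=\frac{t!}C,\qquad
\sum_{n\in\Lambda:\,W_n\cap B\neq\emptyset}c_n\le\frac{2^{-t}}C\quad\text{for all }B\in\M_{t-1}.
\]
Taking singletons for $B$, we see that $c_n\le1$. By \eqref{split} and \eqref{Phi} we have $\sum c_n\xi_n\in\Phi_t$, and so $\|\sum c_n\hat g_n\|_\Phi\le3$.

Lemma \ref{gluing}, applied to the functionals $c_ng_n/5$, gives $F\in X^*$ with $\|F\|\le4$ and $|F(x_n)|\ge\delta c_n/5$ for $n\in\Lambda$. Using \eqref{upper} for $T^*F$, we obtain
\[
\frac{\delta\,t!}{5C}\le\sum_{n\in\Lambda}|F(x_n)|
\le4+\sum_{n\in\Lambda}|F(Th_{s_n})|\le4+4\|T\|m_t .
\]
The constants $C$ and $\delta$ do not depend on $t$, and $m_t/t!\to0$. Letting $t\to\infty$ along $b$ gives a contradiction.
\end{proof}

The absence of $c_0$ now allows us to remove $E$ from this statement.

\begin{corollary}\label{branch2}
For every $T\in\Lin(X)$ and every branch $b$ we have $\dist(Th_s,H_b)\to0$ as $s\to\infty$ along $b$.
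\end{corollary}

\begin{proof}
Write $Th_s=e_s+u_s+r_s$ with $e_s\in E$, $u_s\in H_b$ and $r_s\to0$. Suppose that $e_s\not\to0$. Choose an infinite set $L\subset b$ on which $\inf\|e_s\|>0$ and $\sum\|r_s\|\le1$. By Corollary \ref{standard}(b), $\|e\|\le\|e+u\|$ for $e\in E$ and $u\in H_b$. So for $B\in\M_0$ with $B\subset L$, the estimate \eqref{upper} yields
\[
\Bigl\|\sum_{s\in B}\pm e_s\Bigr\|\le1+\|T\|\,m_{t_0}.
\]
This contradicts Lemma \ref{families}(b).
\end{proof}

We now pass from branches to arbitrary vectors, using the seminorms \eqref{beta}.

\begin{proposition}\label{notdiffuse}
For every $T\in\Lin(X)$ and $\delta>0$, the set $\{y\in B_X:\dist(Ty,\C y)>\delta\}$ is not diffuse.
\end{proposition}

\begin{proof}
Assume the contrary. After rescaling and changing $\delta$, we may suppose that $\|T\|\le1$ and that the open set
\[
\Sigma=\{y:\|y\|<1/4,\ \dist(Ty,\C y)>\delta\}
\]
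is diffuse. Note that $\delta<\|y\|<1/4$ on $\Sigma$.

\emph{Step 1: removing a finite-dimensional subspace.} For each finite-dimensional $G\subset X$ there is a weak neighbourhood $U$ of zero such that
\begin{equation}\label{G}
\dist(Ty,\C y+G)\ge\delta/6,\qquad y\in\Sigma\cap U .
\end{equation}
To see this, let $\nu$ be the maximum of the moduli of finitely many elements of $B_{X^*}$, chosen so that $\|v\|\le2\nu(v)$ on $G$. Take $U=\{y:\nu(y),\nu(Ty)<\delta^2/12\}$.

Let $y\in\Sigma\cap U$ and $z=Ty-\lambda y$. From $\|z\|\ge\delta$ and $\|z\|\ge|\lambda|\delta-1$ we get $1+|\lambda|\le3\|z\|/\delta^2$, whence $\nu(z)\le\|z\|/4$. For $v\in G$ it follows that
\[
\|z\|\le\|z+v\|+2\nu(v)\le3\|z+v\|+2\nu(z)\le3\|z+v\|+\|z\|/2 .
\]
This proves \eqref{G}.

\emph{Step 2: choosing the stages.} Fix a root stage $k_0$ with $\eps:=1/k_0<\delta/48$. For $n\ge1$ we construct a stage $k_n$ with parent $k_{n-1}$ and family $\y_n=(y_{n,l})_{l\le N_n}$, together with functionals $f_{n,l}\in X^*$, so that
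\begin{itemize}
\item[(1)] $\|f_{n,l}\|\le4$ and $|f_{n,l}(Ty_{n,l})|\ge\delta/12$;
\item[(2)] $f_{n,l}$ vanishes at $y_{n,l}$ and on $G_n:=\spn\{h_s:s\in\Gamma_{k_0}\cup\dots\cup\Gamma_{k_{n-1}}\}$;
\item[(3)] $f_{n,l}(h_s)=0$ if $s\in\Gamma_k$, $k\ge k_n$, is not minimal and $|f_{n,l}(y(s))|\le\eps_k$;
\item[(4)] $|f_{i,l'}(y_{n,l})|\le\eps$ for all $1\le i<n$ and all $l,l'$.
\end{itemize}

Suppose this is done up to $n-1$, and put $p=k_{n-1}$. Choose a weakly open neighbourhood $U$ of zero such that \eqref{G} holds for $G_n$ and every $y\in\Sigma\cap U$ satisfies
\[
|f_{i,l'}(y)|<\eps\quad\text{for all }i<n\text{ and all }l',\qquad
\bigl\|a_p+|Py|\bigr\|_\infty<3 .
\]
The last requirement restricts only finitely many coordinates of $Py$, because $a_p\in c_0$, $\|a_p\|_\infty<3$ and $\|Py\|_\infty<1/4$.

The set $\Sigma\cap U$ is open and diffuse. It therefore contains a family $\y_n$ from $\mathcal D$ with $4\pi(\y_n)\le2^{-d_p}\eps^2/160$. By Corollary \ref{standard}(a), the pair $(p,\y_n)$ satisfies \eqref{adm1} for all large $k$. It also satisfies \eqref{adm2}. Let $k_n$ be a step at which this pair is listed and admissible, so late that $\dist(Ty_{n,l},X_{k_n-1})<\delta/60$ for all $l$.

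By \eqref{G} there is $f\in B_{X^*}$ vanishing on $\C y_{n,l}+G_n$ with $|f(Ty_{n,l})|\ge\delta/6$. Let $f_{n,l}$ be the extension of $f|_{X_{k_n-1}}$ given by Corollary \ref{standard}(a). Then
$|f_{n,l}(Ty_{n,l})|\ge\delta/6-5\delta/60=\delta/12$,
and (1)--(4) hold.

\emph{Step 3: a random branch.} Choose $t_0\in\Gamma_{k_0}$ and $l_n\in\{1,\dots,N_n\}$, $n\ge1$, independently and uniformly. The vertices $t_n=(t_{n-1},l_n)\in\Gamma_{k_n}$, together with $t_0$, form a branch $b$.

For every outcome, $f_{n,l_n}$ vanishes on $H_b$. Indeed, it annihilates $h_{t_i}$ for $i<n$ by (2), for $i=n$ by (2) and (3), and for $i>n$ by (3) and (4). Corollary \ref{branch2} thus gives $f_{n,l_n}(Th_{t_n})\to0$. By (1), the random variables
\[
Z_n:=\bigl|f_{n,l_n}\bigl(T(h_{t_n}-y_{n,l_n})\bigr)\bigr|
\]
satisfy $\liminf Z_n\ge\delta/12$ for every outcome.

On the other hand, $t_{n-1}$ is uniform on $\Gamma_{k_{n-1}}$ and independent of $l_n$. So \eqref{beta} gives
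\[
\mathbb E Z_n\le\eps\max_l\beta_{k_n}(T^*f_{n,l})\le4\eps<\delta/12 .
\]
This contradicts Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{few}]
Proposition \ref{notdiffuse} and Lemma \ref{scalar} give $\Lin(X)=\C I+\J(X)$. The other assertions were proved in Section \ref{construction}.
\end{proof}

\section{Rates in mean ergodic theorems}\label{rates}

Suppose that $X$ is infinite-dimensional and $\Lin(X)=\C I+\J(X)$. Then $I\notin\J(X)$, and $\chi(\lambda I+S):=\lambda$ defines a character of $\Lin(X)$. We record two facts, both consequences of the compactness of $S^2$ for $S\in\J(X)$.
\begin{itemize}
\item[(F1)] If $\chi(R)\neq0$, then $R$ is Fredholm. Indeed, $(\lambda I+S)(\lambda I-S)=\lambda^2I-S^2$.
\item[(F2)] A projection $R$ with $\chi(R)=0$ has finite rank.
\end{itemize}
Since $\chi$ takes only the values $0$ and $1$ on projections, (F2) shows that $X$ is indecomposable.

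\begin{proposition}\label{auto}
Assume in addition that $\chi$ is continuous on bounded sets for the strong operator topology. Then $X$ has the Lotz property and automatic rates.
\end{proposition}

\begin{proof}
Let $-A$ generate a $C_0$-semigroup. Then $n(n+A)^{-1}\to I$ strongly, so $\chi(n(n+A)^{-1})\to1$. By (F1), $(n+A)^{-1}$ is Fredholm for large $n$. Its range $\dom(A)$ is therefore closed as well as dense, and $A$ is bounded.

Suppose the semigroup is bounded and mean ergodic. If $\chi(A)\ne0$, then $\ran(A)$ is closed by (F1). If $\chi(A)=0$, then $\chi(\Ce_t(A))=1$ for all $t$, and so $\chi(Q)=1$. By (F2), $\overline{\ran}(A)=\ran(I-Q)$ is finite-dimensional.

In either case $X=\ker(A)\oplus\ran(A)$ with $\ran(A)$ closed, and the restriction $A_0$ of $A$ to $\ran(A)$ is invertible. Now \eqref{rate} follows from
\[
\Ce_t(A)-Q=t^{-1}(I-T(t))A_0^{-1}(I-Q).
\]
For a mean ergodic power-bounded operator $T$, the same argument applies with $A=I-T$ and the means $n^{-1}\sum_{k<n}T^k$.
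\end{proof}

To obtain the continuity of $\chi$ we use the following lemma, proved in the Appendix.

\begin{lemma}\label{enflo}
There are a separable reflexive space $E_0$ and a contraction $P_0:E_0\to c_0$ with the following property. Suppose a Banach space $X$ contains $E_0$ isometrically and $P_0$ extends to a contraction $X\to\overline{P_0(E_0)}$. Then there is a linear functional $\tau$ on $\Lin(X)$ with $\tau(I)=1$ which vanishes on completely continuous operators and is continuous on bounded sets for the strong operator topology.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). The space $E\oplus_1E_0$ does not contain $c_0$, since weakly unconditionally Cauchy series converge in both summands \cite{BeP}. Apply Theorem \ref{few} to this space, with $P(e,x)=P_0x$. The resulting space $X$ serves in (ii), and hence in (iii). The functional $\tau$ of Lemma \ref{enflo} coincides with $\chi$. By Proposition \ref{auto}, $X$ also serves in (iv) and (v).

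Conversely, let a separable space $X$ contain $c_0$. By \cite{So}, $X$ is isomorphic to $c_0\oplus Z$ for some $Z$. Thus $X$ is decomposable, which excludes (ii) and (iii). For $A=\operatorname{diag}(n)\oplus0$, the operator $-A$ is an unbounded generator, which excludes (v). For $A=\operatorname{diag}(1/n)\oplus0$, the means converge strongly to zero on $c_0$ but have norm one there for every $t$. This excludes (iv).
\end{proof}

\begin{remark}
Take $E=L_1$, the space on which the sharpness examples of \cite{GT} are built. On its superspace $X$, the condition $\overline{\ran}(A)=X$ for a bounded semigroup already forces $A$ to be bounded and invertible. So none of the intermediate rates present on $E$ occurs for a mean ergodic semigroup on $X$.
\end{remark}

\section{Optimality of the results}\label{optimality}

We show that two natural strengthenings of Theorem \ref{main} are false. The first concerns the ideal in (ii).

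\begin{proposition}
If a Banach space $X$ contains $\ell_1\oplus\ell_2$, then some operator on $X$ is not of the form scalar plus compact.
\end{proposition}

\begin{proof}
The inclusion $\ell_1\to\ell_2$ is $2$-summing. It therefore extends to a $2$-summing operator $S:X\to\ell_2\subset X$; see \cite[Chapters 2 and 4]{DJT}. This operator lies in $\J(X)$ and is not compact. If $S-\lambda I$ were compact, then $\lambda I\in\J(X)$, so $\lambda=0$, a contradiction.
\end{proof}

The second concerns (iv). We cannot require \emph{all} bounded semigroups on the superspace to satisfy \eqref{rate}. This follows from the next statement, because Bourgain and Delbaen \cite{BD} constructed separable infinite-dimensional $\mathcal L_\infty$-spaces not containing $c_0$.

\begin{proposition}
If a Banach space $X$ contains a separable infinite-dimensional $\mathcal L_\infty$-space $E$, then $X$ carries a bounded norm continuous semigroup whose Ces\`aro means do not converge in norm.
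\end{proposition}

\begin{proof}
The space $E$ has a normalized basis $(e_n)$ \cite{JRZ}, with partial sum projections $R_n$. Its bidual is injective \cite{LR}, so the inclusion $E\to E^{**}$ extends to an operator $J:X\to E^{**}$. The operators $Q_n=R_n^{**}J$ map $X$ into $E$, are uniformly bounded, and satisfy $Q_nQ_m=Q_{\min(n,m)}$.

We use a diagonal construction as in \cite{FLW} and \cite{Mu}. With $Q_0=0$, put $A=\sum_{n\ge1}2^{-n}(Q_n-Q_{n-1})$. Then
\[
e^{-tA}=I-\sum_{n\ge1}\bigl(1-e^{-t2^{-n}}\bigr)(Q_n-Q_{n-1}),
\]
and summation by parts gives $\|e^{-tA}\|\le1+\sup_n\|Q_n\|$. Since $Ae_n=2^{-n}e_n$, we have $\Ce_t(A)e_n\to0$ for each $n$. However, $\sup_n\|\Ce_t(A)e_n\|=1$ for each $t$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{enflo}. The argument adapts Enflo's averaged traces \cite{En} and Szankowski's transversal partitions \cite{Sz}.

Let $e_\sigma$ and $e_\sigma^*$ be the unit vectors and coordinate functionals indexed by the nonempty finite binary words $\sigma$. A \emph{type of level $k$} is a triple $(k,c,\kappa)$ with $c\in\{0,1\}$ and $\kappa=\pm1$. Assign the eight residues modulo $8$ bijectively to the eight possible triples $(k\bmod2,c,\kappa)$.

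For each type, partition $\{0,1\}^k$ into \emph{blocks}: two words lie in the same block if they differ only at positions in the assigned residue class. Every block has at least $2^{\lfloor k/8\rfloor}$ elements. For a block $B$ of this type and signs $\theta=(\theta_\sigma)_{\sigma\in B}$ put
\[
v_{B,\theta}=\sum_{\sigma\in B}\theta_\sigma(e_\sigma+\kappa e_{\sigma c}),\qquad
u_{B,\theta}=\sum_{\sigma\in B}\theta_\sigma(e^*_\sigma-\kappa e^*_{\sigma c}).
\]

Any such functional $u$ and any such vector $v$ satisfy
\begin{equation}\label{pairing}
|u(v)|\le2 .
\end{equation}
Indeed, $u(v)=0$ if they have the same type or if their levels differ by more than one. In all other cases their residues differ. Their supports then have at most one common word of each length, so at most two common words.

Let $\mathcal F_k$ be the finite set consisting of the functionals $u_{B,\theta}$ of level $k$ and the $e_\sigma^*$ with $|\sigma|=k$. Let $E_0$ be the completion of $\spn\{e_\sigma\}$ in the norm
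\[
\|x\|=\Bigl(\sum_k\max_{u\in\mathcal F_k}|u(x)|^2\Bigr)^{1/2}.
\]
It is a subspace of an $\ell_2$-sum of finite-dimensional spaces, so it is reflexive. The vectors $e_\sigma$ are bounded and tend weakly to zero as $|\sigma|\to\infty$. By \eqref{pairing}, $\|v_{B,\theta}\|\le\sqrt{12}<4$. Define $P_0x$ to be the sequence of all $u(x)$, $u\in\bigcup_k\mathcal F_k$. This is a contraction from $E_0$ into $c_0$.

Let $X$ be as in the lemma. The coordinates of the extension of $P_0$ extend all $e_\sigma^*$ and $u_{B,\theta}$ to elements of $B_{X^*}$. Since the extension takes values in $\overline{P_0(E_0)}$, the formula expressing $u_{B,\theta}$ through the $e_\sigma^*$ remains valid on $X$. For $T\in\Lin(X)$ set
\[
\tau_k(T)=2^{-k}\sum_{|\sigma|=k}e_\sigma^*(Te_\sigma).
\]
Write $\mathbb E_\theta$ for the average over signs, and let $B$ run over the blocks of type $(k,c,\kappa)$. Then
\begin{align*}
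\tau_k(T)-\tau_{k+1}(T)
&=\frac14\sum_{c,\kappa}2^{-k}\sum_{|\sigma|=k}
(e_\sigma^*-\kappa e_{\sigma c}^*)\bigl(T(e_\sigma+\kappa e_{\sigma c})\bigr)\\
&=\frac14\sum_{c,\kappa}2^{-k}\sum_B\mathbb E_\theta\,u_{B,\theta}(Tv_{B,\theta}).
\end{align*}
Hence $|\tau_k(T)-\tau_{k+1}(T)|\le4\cdot2^{-\lfloor k/8\rfloor}\|T\|$, and $\tau_k$ converges in the norm of $\Lin(X)^*$ to a functional $\tau$ with $\tau(I)=1$.

Each $\tau_k$ is continuous for the strong operator topology, so the same holds for $\tau$ on bounded sets. Finally, if $T$ is completely continuous, then $\|Te_\sigma\|\to0$ as $|\sigma|\to\infty$, and $\tau(T)=0$. \qed

\end{document}
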